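\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.3in]{geometry}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\Cat}{\mathcal Cat}
\newcommand{\css}{\mathcal{CSS}}
\newcommand{\Gpd}{\mathcal Gpd}
\newcommand{\PL}{\mathcal{PL}}
\newcommand{\QCat}{\mathcal{QC}at}
\newcommand{\Sets}{\mathcal Sets}
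\newcommand{\Tr}{\mathcal Tr}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}

\begin{document}

\title[Discreteness and rigidification]{Discreteness and rigidification for $(\infty,n)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a model for $(\infty,n)$-categories in which the cells of every dimension form a set, composition is given by operations, and every homotopy coherent algebraic structure can be made strict. The model is Trimble's iterated enrichment, carried out with monotone piecewise linear reparametrizations of the interval. We compare it with $n$-fold complete Segal spaces by functors that preserve finite products strictly. As consequences, we obtain algebraic forms of the homotopy hypothesis, the stable homotopy hypothesis, and the Baez--Dolan periodic table in all dimensions.
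\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In an $(\infty,n)$-category there are cells of every dimension, composition is associative and unital up to coherent higher cells, and the cells above dimension $n$ are invertible in the same weak sense. The best understood ways to make this idea precise are geometric. They include Segal $n$-categories \cite{simpson}, Barwick's $n$-fold complete Segal spaces, and Rezk's $\Theta_n$-spaces \cite{rezktheta}. They are equivalent by work of Bergner and Rezk \cite{br} and of Barwick and Schommer-Pries \cite{bsp}.

Bergner \cite{bergner} asks how far the spaces of cells in a $\Theta_n$-diagram can be replaced by sets. One reason she gives for wanting sets is that the models with a single object should then describe monoidal structures. In her diagrams the Segal maps are levelwise equivalences, so cells that form sets compose strictly. Here we take up her question in a different framework, without using her results. We ask for a model in which the cells of \emph{all} dimensions form sets, every composite is the value of an operation, and monoidal or other algebraic structures are given by strict maps out of cartesian products.

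A candidate comes from Trimble's definition of weak $n$-category \cite[Definition Tr]{leinster}, which was generalized by May \cite{may} and Cheng \cite{cheng} and extended to infinite dimensions by Cheng and Leinster \cite{cl}. An $(n+1)$-category is a category enriched in $n$-categories, except that its $k$-fold compositions are parametrized by the fundamental $n$-groupoid of a space of maps $[0,1]\to[0,k]$. Only strict functors enter the definition, so all interchange laws hold strictly. For this reason Leinster's survey suggests that it is too special already for $n=3$, whereas Simpson proposes comparing it with the Segal-type models \cite[\S 6.4]{simpson}. We use the version in which the maps $[0,1]\to[0,k]$ are monotone and piecewise linear. Other changes of operad have been considered by Cheng and Gurski \cite{cg}.

We prove two main results. The first, Theorem \ref{main}, says that the resulting $\omega$-categories whose cells above dimension $n$ are invertible model $(\infty,n)$-categories. Moreover, the comparison with $n$-fold complete Segal spaces, including the natural weak equivalences that make it an equivalence, involves only functors that preserve finite products. The second, Theorem \ref{rigid}, is a coherence theorem for all algebraic structures at once. For any multi-sorted algebraic theory $\T$ enriched in spaces, strict $\T$-algebras in this model, with strict maps between them, present the $\infty$-category of homotopy coherent $\T$-algebras in $(\infty,n)$-categories. The same holds for weak $n$-categories. For simplicial sets, such rigidification theorems are due to Badzioch \cite{badzioch} and Bergner \cite{multisort}.

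In particular, every monoidal $(\infty,n)$-category comes from a strict monoid in our model. Its $n$-groupoids model homotopy $n$-types, and its Picard $n$-groupoids model stable $n$-types, for every $n\leq\omega$. Its $(n+k)$-categories with exactly one cell in each dimension below $k$ model $E_k$-monoidal $n$-categories, as the periodic table of Baez and Dolan predicts \cite{bd}.

Let us compare with earlier work on algebraic models. The homotopy hypothesis for Grothendieck's $\infty$-groupoids is proved in the recent preprint \cite{openai}, which we do not use. Chanavat and Hadzihasanovic \cite{ch} prove an equivalence between a semistrict algebraic model of $(\infty,n)$-categories and a weak model of their own, rather than a Segal-type model. The stable homotopy hypothesis was proved for $n=2$ by Gurski, Johnson, and Osorno \cite{gjo}, and for all finite $n$ in the non-algebraic Tamsamani model in \cite{mopsv}. Gepner and Haugseng \cite{gh} establish the homotopy invariant form of the periodic table, which we use. For algebraic definitions with strict interchange, its row of monoidal, braided, and symmetric categories is the subject of work of Cheng and Corner \cite{cc}.

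The main difficulty is that a comparison in one dimension must be compatible with products, and with the fundamental groupoid functor, before it can be applied to the mapping objects in the next dimension. The usual rectification functors are left adjoints and do not preserve products. We replace them by a nerve, a category of directed paths, and an explicit span that joins their composite to the identity. The nerve adapts Cordier's coherent nerve, using cubes of paths in a simplex as Adams did \cite{adams}. The directed paths are modeled on the exit paths of a stratified space \cite[\S A.6]{ha}.

Our proof needs both monotonicity and piecewise linearity, and we do not claim the same conclusions for the operad of all continuous maps; see Remark \ref{original}. Our equivalences are between relative categories, and we do not construct model structures.

Section 2 fixes conventions, and Section 3 defines the model. In Section 4 we compare several geometric models by product-preserving functors. Sections 5, 6, and 7 construct the nerve, the directed paths, and the span, respectively. We treat $\omega$-groupoids in Section 8, and prove the two main results in Sections 9 and 10. Section 11 contains the proof of a lifting result that is used in Sections 6 and 7.

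\section{Some background}

A \emph{polyhedron} is a compact Euclidean polyhedron, and maps of polyhedra are piecewise linear. Finitely many subpolyhedra can be made full subcomplexes of one triangulation, and a map can be made simplicial while given subpolyhedra are kept as subcomplexes \cite{rs}. Let $I=[0,1]$. We write $\Delta[r]$ for the representable simplicial set, and
\[ \Delta^r=\{1=u_0\geq u_1\geq\dots\geq u_r\geq u_{r+1}=0\} \]
for the geometric simplex. Simplicial operators act by deleting and repeating coordinates.

\begin{definition}
A \emph{PL space} is a presheaf of sets $Y$ on polyhedra such that, for each finite cover of a polyhedron by subpolyhedra, compatible elements glue uniquely. We denote the category of PL spaces by $\PL$.
\end{definition}

We write elements of $Y(K)$ as maps $K\to Y$, and any formula involving points of PL spaces is meant for such families of points. Polyhedra are PL spaces, and a topological space defines one via continuous maps. The simplicial set $\Sing Y=Y(\Delta^\bullet)$ is a Kan complex, because a simplex retracts onto its horns. We define weak equivalences and fibrations in $\PL$ by applying $\Sing$. By triangulation, acyclic fibrations have the right lifting property for all inclusions of polyhedra, and fibrations have it for those inclusions that are homotopy equivalences. Let $PY(x,y)$ be the PL space of paths from $x$ to $y$; its $K$-points are the maps $K\times I\to Y$ that are constant at $x$ and $y$ on the two ends.

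\begin{definition}
Let $E(k)$ be the PL space of nondecreasing paths from $0$ to $k$ in the polyhedron $[0,k]$. Given $p\in E(k)$ and consecutive paths $\gamma_1,\dots,\gamma_k$, let $p(\gamma_1,\dots,\gamma_k)$ be the composite of $p$ with the map on $[0,k]$ obtained by placing the $\gamma_i$ end to end. The same formula makes $E$ a nonsymmetric operad in $\PL$.
\end{definition}

The space $E(0)$ is a point, and each $E(k)$ is contracted by the homotopy
\[ \max\bigl(p(t)-ks,\min(kt,p(t)+ks)\bigr),\qquad s\in I. \]
Let $\mu\in E(2)$ be $t\mapsto 2t$. For $k\geq1$, an element of $E(k)$ is uniquely the composite of $t\mapsto kt$ with an element of $E(1)$. In particular, $E$ is generated by $E(0)$, $E(1)$, and $\mu$.

We use the following facts about quasi-categories from \cite[\S 1.2.12, 3.3.1.5, 4.1.1.3]{htt}. A map out of $\partial\Delta[r]$, for $r\geq1$, has a filler if its last vertex goes to a terminal object. A fiberwise equivalence of right fibrations is an equivalence. The inclusion of a terminal object is right anodyne. If $f$ and $gf$ are right anodyne and $g$ is a monomorphism, then $g$ is right anodyne. We write $R_x$ for the fiber of $R\to X$ over $x$, so $(X_{/y})_x$ is the mapping space from $x$ to $y$.

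Finally, a $0$-fold complete Segal space is a space. An \emph{$(n+1)$-fold complete Segal space} is a simplicial object $W$ in $n$-fold complete Segal spaces such that the Segal condition holds, $W_0$ is essentially constant, and $W_{\bullet,0,\dots,0}$ is complete. We read these conditions with homotopy limits, so that no Reedy fibrancy is assumed. Let $\css_n$ be the category of functors from $(\Delta^{\op})^n$ to Kan complexes that satisfy them. Its localization at the levelwise weak equivalences is the $\infty$-category $\Cat_{(\infty,n)}$. Let $\Cat_{(n,n)}$ be the full subcategory of objects whose $n$-fold iterated mapping spaces are homotopy discrete.

\section{Iterated enrichment}

We first list the data that are carried from one dimension to the next.

\begin{definition}
A \emph{setting} is a category $\V$ with finite products and a subcategory of weak equivalences containing the isomorphisms, together with functors $\Pi\colon\PL\to\V$ and $\pi\colon\V\to\Sets$ that preserve finite products. We require that $\pi$ invert weak equivalences and that $\pi\Pi\cong\pi_0$.
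\end{definition}

\begin{example}
The category $\PL$ is a setting with $\Pi=\id$, and $\Sets$ is one with $\Pi=\pi_0$. The category $\QCat$ of quasi-categories is a setting with $\Pi=\Sing$, and $\css_n$ is one with $\Pi Y$ the constant diagram at $\Sing Y$. In each case $\pi$ gives the set of equivalence classes of objects. If $\I$ has an initial object $\mathbf 0$, then $\V^\I$ is a setting with levelwise weak equivalences, constant $\Pi$, and $\pi$ computed at $\mathbf 0$.
\end{example}

\begin{definition}
An \emph{$E$-category} $A$ in a setting $\V$ consists of a set of objects, mapping objects $A(x,y)$ in $\V$, and maps
\[ \Pi E(k)\times A(x_0,x_1)\times\dots\times A(x_{k-1},x_k)\to A(x_0,x_k),\qquad k\geq0, \]
that are compatible with the composition and unit of the operad $\Pi E$. We denote by $\V^+$ the category of $E$-categories and strict functors.
\end{definition}

We write composites as $p(a_1,\dots,a_k)$, and write $1_x$ for the nullary composite. Applying $\pi$ to the mapping objects of $A$ gives a category $hA$. We make $\V^+$ into a setting as follows. A functor is a weak equivalence if it is a weak equivalence on mapping objects and is essentially surjective on homotopy categories. The set $\pi A$ consists of the isomorphism classes in $hA$. The $E$-category $\Pi Y$ has the points of $Y$ as objects, with mapping objects $\Pi(PY(x,y))$. When $\V=\PL$ we write $PY$ for this $E$-category.

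\begin{definition}
Write $\V^{+n}$ for the $n$-fold iterate of this construction. The setting of \emph{$n$-categories} is $\Tr_n=\Sets^{+n}$, and we denote its functor $\Pi$ by $\Pi_n$.
\end{definition}

To allow cells of all dimensions we follow \cite{cl}. The category $\V^+$ and its functor $\Pi$ depend only on the pair $(\V,\Pi)$. Start with the pair $\mathcal U$ given by $\Sets$ and the functor taking a PL space to its set of points. Taking objects gives a map of pairs $\mathcal U^+\to\mathcal U$, and hence a tower of truncation functors $\mathcal U^{+(k+1)}\to\mathcal U^{+k}$. Its limit is a pair $(\Tr_\omega,\Pi_\omega)$ with $\Tr_\omega\cong\Tr_\omega^+$. Its objects, the \emph{$\omega$-categories}, are globular sets with operations, and limits are computed on the underlying globular sets.

\begin{definition}
An $\omega$-category is an \emph{$\omega$-groupoid} if, for each cell $f\colon x\to y$ of positive dimension, there are cells $g\colon y\to x$, $\mu(f,g)\to1_x$, and $\mu(g,f)\to1_y$. These objects form a setting $\Gpd$. The set $\pi A$ consists of the objects modulo $1$-cells, and a weak equivalence is a map that induces bijections on $\pi$ of $A$ and of all its iterated mapping objects. We set
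\[ \Tr_{\infty,n}=\Gpd^{+n}. \]
\end{definition}

Thus $\Tr_{\infty,n}$ is the full subcategory of $\Tr_\omega$ on the objects whose cells above dimension $n$ have weak inverses. Observe that $\Gpd$ is the part of $\Gpd^+$ where $hA$ is a groupoid, with the same weak equivalences.

Next we introduce a notion of equivalence that can be iterated.

\begin{definition}
A \emph{morphism of settings} $\V\to\W$ is a functor $F$ that preserves finite products and weak equivalences and satisfies $\pi F\cong\pi$, together with a natural \emph{structure map} $\alpha\colon\Pi\to F\Pi$. A natural map $F\to F'$ is \emph{compatible} if it carries one structure map to the other. We write $F\approx F'$ if two morphisms are joined by a finite zigzag of compatible natural weak equivalences between morphisms. We call $F$ a \emph{strong equivalence} if there is a morphism $H$ with $HF\approx\id$ and $FH\approx\id$.
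\end{definition}

A morphism $F$ induces a morphism $F^+$, which applies $F$ to mapping objects and restricts the resulting action of $F\Pi E$ along $\alpha$.

\begin{lemma}\label{formal}
Let $F\colon\V\to\W$ be a strong equivalence.
\begin{enumerate}
\item The functor $F$ induces an equivalence of localizations, in which $\alpha$ becomes invertible.
\item The morphisms $F^+$ and $F^\I$ are strong equivalences.
\item Let $\W_0\subseteq\W$ be a full subcategory that is closed under weak equivalence. If $\W_0$ and $F^{-1}\W_0$ are closed under finite products and contain the values of $\Pi$, then $F$ restricts to a strong equivalence between them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be an inverse, with structure map $\beta$. The zigzags show that $F$ and $H$ induce inverse equivalences, and that $H\alpha\circ\beta$ and $F\beta\circ\alpha$ become invertible. Hence $\alpha$ has both a left and a right inverse, proving (1).

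A compatible natural weak equivalence $F\to F'$ gives strict functors $F^+A\to F'^+A$ that are the identity on objects. They form a compatible natural weak equivalence. Since $(HF)^+=H^+F^+$, we get (2) for $F^+$, and the case of $F^\I$ is immediate. For (3), the functor $H$ and all functors in the zigzags respect the given subcategories.
\end{proof}

\section{Spaces, quasi-categories, and complete Segal spaces}

For a finite cover $\mathcal C$ of a polyhedron $K$ by subpolyhedra, let $\Sing^{\mathcal C}K\subseteq\Sing K$ consist of the simplices that lie in a member of $\mathcal C$. This inclusion is a weak equivalence. Indeed, an ordered triangulation of a polyhedron is weakly equivalent to its singular complex, and we can glue these equivalences over the members of $\mathcal C$.

For a simplicial set $X$, define
\[ LX(K)=\operatorname*{colim}_{\mathcal C}\Hom(\Sing^{\mathcal C}K,X). \]
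We call its elements \emph{germs}. Given a cover of a subpolyhedron $K'\subseteq K$, triangulate $K$ so that the members of the cover are subcomplexes and $K'$ is full. Then the closed simplices form a cover of $K$ whose restriction to $K'$ refines the given one. It follows that $LX$ is a PL space. Since the colimit is filtered, $L$ preserves finite limits. There is an evident map $\alpha\colon Y\to L\Sing Y$.

\begin{prop}\label{plkan}
The functor $L$ takes Kan fibrations to fibrations. The functors $\Sing\colon\PL\to\css_0$ and $L$ are inverse strong equivalences.
\end{prop}

\begin{proof}
The first claim holds because $\Sing^{\mathcal C}$ takes the inclusion of a horn in a simplex to an inclusion of contractible simplicial sets.

For a Kan complex $X$, let $X'_r=\Hom(\Sing\Delta^r,X)$. We claim that the restriction maps $X\leftarrow X'\to\Sing LX$ are acyclic fibrations. Let $\mathcal F$ be the set of facets of $\Delta^r$. The two lifting problems amount to extending a map to $\Sing\Delta^r$ from $\Delta[r]\cup\Sing^{\mathcal F}\partial\Delta^r$, and from $\Sing^{\mathcal C\cup\mathcal F}\Delta^r$ for a sufficiently fine $\mathcal C$. Both subcomplexes are contractible, so the extensions exist.

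These two maps are compatible with the evident structure map $\Sing Y\to(\Sing Y)'$. Hence $\Sing\circ L\approx\id$, and $\alpha$ is a weak equivalence. The latter gives $\id\approx L\circ\Sing$.
\end{proof}

For the geometric models, the choice of structure maps does not matter. Let $\mathbb I[m]$ be the nerve of the contractible groupoid on $m+1$ objects.

\begin{lemma}\label{structure}
Let each of $\V$ and $\W$ be $\QCat$ or $\css_1$. Consider the functors $\V\to\W$ that preserve finite products, weak equivalences, and $\pi$. Every such functor has a natural weak equivalence to a morphism of settings. If two morphisms $F$ and $F'$ are joined by a zigzag of natural weak equivalences of such functors, then $F\approx F'$.
\end{lemma}

\begin{proof}
Let $C^\bullet\to\Delta[\bullet]$ be a projectively cofibrant replacement among cosimplicial objects in the Joyal model structure, and put $X^\sharp=\Hom(C^\bullet,X)$. Both cosimplicial objects are Reedy cofibrant. Therefore the left adjoint of $(-)^\sharp$ preserves monomorphisms and is naturally weakly equivalent to the identity. It is thus left Quillen, and $X\to X^\sharp$ is an equivalence of quasi-categories for each quasi-category $X$ \cite[1.4.4]{hovey}. On $\css_1$ we apply $(-)^\sharp$ and $(-)^{\mathbb I[1]}$ levelwise.

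Let $H$ be a functor as in the statement. Let $Z^r$ be $H\Pi\Delta^r$, or its level zero when $\W=\css_1$; it is a contractible Kan complex. By the Yoneda lemma, a structure map for $H^\sharp$ is a cosimplicial map $C^\bullet\to Z^\bullet$. Such a map exists by cofibrancy. Any two lift along the acyclic fibration $(Z^\bullet)^{\mathbb I[1]}\to Z^\bullet\times Z^\bullet$, so the corresponding morphisms are joined by a compatible zigzag through $(H^{\mathbb I[1]})^\sharp$.

Now apply $(-)^\sharp$ to the given zigzag. Each of its arrows becomes compatible if we choose a structure map on its source and push it forward. The same holds for $F\to F^\sharp$ and $F'\to F'^\sharp$, and the result follows.
\end{proof}

\begin{prop}\label{qcatcss}
There is a strong equivalence $\QCat\to\css_1$ that induces the usual equivalence of localizations.
\end{prop}

\begin{proof}
Write $K^t$ for a simplicial set regarded as a levelwise discrete simplicial space. Choose a Reedy cofibrant replacement $D^\bullet\to\Delta[\bullet]^t$ with respect to the projective model structure on simplicial spaces. Then $W^f=\Map(D^\bullet,W)$ is a product-preserving Reedy fibrant replacement on $\css_1$. Put
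\[ (cX)_{k,m}=\Hom(\Delta[k]\times\mathbb I[m],X),\qquad dW=W^f_{\bullet,0}. \]
Joyal and Tierney \cite{jt} show that $c$ and $(-)_{\bullet,0}$ are right Quillen equivalences between the Joyal and the complete Segal space model structures. Since $(cX)_{\bullet,0}=X$, the map $X\to dcX$ is a weak equivalence.

For the other composite, let
\[ \widetilde W_{k,m}=\Hom\bigl((\Delta[k]\times\mathbb I[m])^t\times\Delta[m],W^f\bigr). \]
As $m$ varies, the source is a cosimplicial resolution of $\Delta[k]^t$, and it remains one if we omit $\mathbb I[m]$ or $\Delta[m]$. So the projections give levelwise weak equivalences $W\to W^f\to\widetilde W\leftarrow cdW$. Now apply Lemma \ref{structure}.
\end{proof}

\section{A nerve for $E$-categories}

In this section and the next two, $E$-categories are taken in $\PL$.

For $\delta\in I$, let $\Gamma_\delta$ be the broken line through $(0,0)$, $(\delta,0)$, $(\delta,\delta)$, and $(1,1)$. Equivalently, a point $(u,v)$ of $I^2$ lies on $\Gamma_\delta$ when $u\leq\max(v,\delta)$, with equality if $v>0$. From this description,
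\begin{equation}\label{maxrule}
(u,v)\in\Gamma_\delta\ \text{ and }\ (v,w)\in\Gamma_{\delta'}\quad\text{imply}\quad(u,w)\in\Gamma_{\max(\delta,\delta')}.
\end{equation}

\begin{definition}
Let $Q^r\subseteq P\Delta^r$ have the vertices $0,\dots,r$ as objects. The space $Q^r(i,j)$ consists of the paths $\omega$ whose coordinates $\omega_a$ are nondecreasing, and such that for all $i<a<b\leq j$ the curve $(\omega_a,\omega_b)$ lies on some $\Gamma_\delta$. The \emph{nerve} of an $E$-category $A$ is $NA=\Hom(Q^\bullet,A)$.
\end{definition}

Concatenation only adds pairs of coordinates that follow $\Gamma_1$, and repeating a coordinate only adds pairs that follow $\Gamma_0$. Thus $Q^\bullet$ is a cosimplicial $E$-category. The space $Q^r(i,j)$ is empty for $i>j$ and is a point for $i=j$. The structure map $\Sing Y\to NPY$ takes $\sigma\colon\Delta^r\to Y$ to the functor $\omega\mapsto\sigma\omega$.

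\begin{lemma}
For $i<j$, the functions $\delta_a=\max_t(\omega_a(t)-\omega_{a+1}(t))$, for $i<a<j$, and the path $\omega_{i+1}+\dots+\omega_j$ give an isomorphism
\[ Q^r(i,j)\cong I^{j-i-1}\times E(j-i). \]
\end{lemma}

\begin{proof}
We may take $i=0$ and $j=r$. Fix $\delta\in I^{r-1}$, and consider the set of $u\in\Delta^r$ with $(u_a,u_{a+1})\in\Gamma_{\delta_a}$ for $0<a<r$. We claim that it is a monotone arc from vertex $0$ to vertex $r$, on which $u_r$ is injective wherever it is positive. This follows by induction. When we add a coordinate $u_{r+1}$, the arc lifts uniquely, except that a segment is inserted over the point where $u_r=\delta_r>0$, if there is one. A positive value of $u_{r+1}$ determines $u_r=\max(u_{r+1},\delta_r)>0$.

The pairs $(\delta,u)$ of this kind form a polyhedron. The map $(\delta,u)\mapsto(\delta,\sum u_a)$ is a bijection from it onto $I^{r-1}\times[0,r]$, and hence a piecewise linear isomorphism. Together with \eqref{maxrule}, this gives the result.
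\end{proof}

Call a path \emph{linear} if its component in $E(j-i)$ is linear. An $E(1)$-equivariant map out of $Q^r(0,r)$ is freely determined by its values on linear paths. In particular, an $r$-simplex of $NA$ with first vertex $x$ and last vertex $y$ has an associated \emph{cube} $I^{r-1}\to A(x,y)$.

\begin{lemma}\label{cubes}
For $r\geq1$, a map $\partial\Delta[r]\to NA$ determines a map $\partial I^{r-1}\to A(x,y)$. Taking cubes gives a bijection between its fillers and the extensions of this map to $I^{r-1}$. The same holds for an inner horn $\Lambda^j[r]\to NA$, with the facet $\delta_j=0$ omitted from $\partial I^{r-1}$.
\end{lemma}

\begin{proof}
The faces $d_0$ and $d_r$ define a functor $F$ on all mapping spaces of $Q^r$ except $Q^r(0,r)$. To complete $F$ is to give an $E(1)$-equivariant map on $Q^r(0,r)$ that respects the compositions
\[ \mu\colon Q^r(0,a)\times Q^r(a,r)\to Q^r(0,r),\qquad 0<a<r. \]
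It suffices to check this condition on linear paths, since $\mu(g(-),g'(-))$ is a reparametrization of $\mu$ for all $g,g'\in E(1)$. Every path with $\delta_a=1$ is uniquely of the form $f(\mu(\omega,\omega'))$, with $f\in E(1)$ and $\omega,\omega'$ linear. So the condition prescribes $F$ exactly over the facet $\delta_a=1$.

The face $d_a$ prescribes $F$ over the facet $\delta_a=0$. These prescriptions agree on intersections of facets, by associativity in $A$, functoriality of the faces, and the simplicial identities. Therefore they glue.
\end{proof}

For $i\leq r$ and $\omega\in Q^{r+1}(i,r+1)$, define a point $e\omega$ of $\Delta^r$, and a path $\bar\omega$ in $\Delta^r$ from $i$ to $e\omega$, by
\[ (e\omega)_a=\max_t\bigl(\omega_a(t)-\omega_{r+1}(t)\bigr),\qquad\bar\omega_a=\min\bigl(\omega_a,(e\omega)_a\bigr). \]
These formulas give $1$ for $a=0$ and $0$ for $a=r+1$, so both constructions are natural in $[r]$. If $c_1,\dots,c_k$ are paths in $Q^r$ and $\omega'=p(c_1,\dots,c_k,\omega,1,\dots,1)$, then
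\begin{equation}\label{endpoint}
e\omega'=e\omega,\qquad\bar\omega'=p(c_1,\dots,c_k,\bar\omega,1,\dots,1).
\end{equation}

We can now define a natural map
\[ \rho\colon\Sing A(x,y)\to(NA_{/y})_x. \]
For $b\colon\Delta^r\to A(x,y)$, the functor $\rho b\colon Q^{r+1}\to A$ is constant at $x$ on $Q^r$. It takes $\omega\in Q^{r+1}(i,r+1)$ to the result of applying $\omega_{r+1}\in E(1)$ to $b(e\omega)$. It is a functor by \eqref{endpoint}.

\begin{prop}\label{nerve}
The nerve $NA$ is a quasi-category with homotopy category $hA$, and $\rho$ is a weak equivalence. Hence $N\colon\PL^+\to\QCat$ is a morphism of settings, and it reflects weak equivalences.
\end{prop}

\begin{proof}
A cube retracts onto the union of all but one of its facets, so inner horns have fillers by Lemma \ref{cubes}. An edge of $NA$ is a point of a mapping space, and a $2$-simplex with edges $a_{01},a_{12},a_{02}$ is a path from $a_{02}$ to $\mu(a_{01},a_{12})$. This identifies the homotopy category.

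Take a map $b_0\colon\partial\Delta^r\to A(x,y)$ and a filler $c$ of $\rho b_0$. We must extend $b_0$ to a simplex $b$ such that $\rho b$ is homotopic to $c$ relative to the boundary. For any $b$, the cube of $\rho b$ is $\delta\mapsto f_\delta(b(e\delta))$, where $f\colon I^r\to E(1)$ does not depend on $b$ and
\[ (e\delta)_a=\max(\delta_a,\dots,\delta_r). \]
The map $e\colon(I^r,\partial I^r)\to(\Delta^r,\partial\Delta^r)$ is a homeomorphism over the interior of $\Delta^r$, so it is a homotopy equivalence of pairs. The family $f$ is homotopic to the constant family at the identity. Consequently $b\mapsto f(be)$ is a bijection from relative homotopy classes of extensions of $b_0$ to those of $f(b_0e)$. We can therefore choose $b$ so that the cubes of $\rho b$ and $c$ are homotopic relative to $\partial I^r$.

Let $A^I$ be the $E$-category with mapping spaces $A(x,y)^I$. By Lemma \ref{cubes}, the homotopy of cubes gives an $r$-simplex $C$ of $(N(A^I)_{/y})_x$ whose boundary consists of constant paths. To a simplex $(\theta,\tau)$ of $\Delta[r]\times\Delta[1]$, assign the functor that takes $\omega$ to the value of $(\theta^*C)(\omega)$ at the time $\tau(e\omega)$. This is the required homotopy between $\rho b$ and $c$.
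\end{proof}

\section{Directed paths in quasi-categories}

We now construct an inverse to $N$. A path in $LX$ can cross an edge of $X$ in either direction, so we modify the definition of a germ.

\begin{definition}
A \emph{past} over a polyhedron $K$ is a subpolyhedron $C\subseteq K\times I$ that contains $K\times0$, misses $K\times1$, and contains $(z,t')$ whenever it contains $(z,t)$ and $t'\leq t$.

An \emph{index} $\lambda$ over $K$ is a finite cover of $K\times I$ by subpolyhedra, together with a finite set of pasts. Let $J_\lambda\subseteq\Sing(K\times I)$ consist of the simplices that lie in a member of the cover, and whose vertices in each of the pasts form an initial segment. A \emph{directed germ} over $K$ in a simplicial set $X$ is an element of the filtered colimit
\[ DX(K)=\operatorname*{colim}_\lambda\Hom(J_\lambda,X). \]
\end{definition}

A past $C$ over a subpolyhedron of $K$ extends to the past $C\cup(K\times0)$. So $DX$ is a PL space, by the argument used for $LX$, and $D$ preserves finite products. Restriction to $K\times0$ and to $K\times1$ gives the \emph{start} and the \emph{end} of a directed germ, both in $LX(K)$.

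Let $SX$ have the vertices of $X$ as objects, and let $SX(x,y)$ consist of the directed germs with constant start $x$ and constant end $y$. For $p\colon K\to E(k)$ and $1\leq i\leq k$, put
\[ U_i=p^{-1}[i-1,i]\subseteq K\times I,\qquad\hat p_i(z,t)=\bigl(z,\min(1,\max(0,p(z,t)-i+1))\bigr). \]
Since $p$ is monotone, the preimage of a past under $\hat p_i$ is a past. Define $p(\phi_1,\dots,\phi_k)$ to be $\phi_i\hat p_i$ on the simplices in $U_i$, using a sufficiently fine index. On overlaps these maps are constant, so they glue. The axioms hold as they do for ordinary paths, and we obtain a product-preserving functor $S$ to $\PL^+$. Its structure map $PY\to S\Sing Y$ takes $\gamma\colon K\times I\to Y$ to $\Sing\gamma$.

We defer the proof of the next result to Section \ref{deferred}.

\begin{prop}\label{lifting}
Let $R\to X$ be a right fibration of quasi-categories, and let $\top$ be a terminal object of $R$, lying over $y$. For an object $x$ of $X$, let $T\subseteq DR$ consist of the directed germs that start in $L(R_x)$ and have constant end $\top$. Then both maps
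\[ L(R_x)\longleftarrow T\longrightarrow SX(x,y) \]
are acyclic fibrations.
\end{prop}

\begin{prop}\label{unit}
The functor $S\colon\QCat\to\PL^+$ is a morphism of settings, and $NS\approx\id$.
\end{prop}

\begin{proof}
Given $\omega\colon K\to Q^r(i,j)$, the sets $\{\omega_a=0\}$ for $i<a\leq j$ are pasts. Sending a point of $K\times I$ to the largest $a$ for which $\omega_a>0$ therefore defines a directed germ in $\Delta[r]$. We obtain a cosimplicial map $Q^\bullet\to S\Delta[\bullet]$, and hence a natural map $\eta\colon X\to NSX$ that is bijective on vertices.

Apply Proposition \ref{lifting} to $R=X_{/y}$. Together with Propositions \ref{nerve} and \ref{plkan}, it gives a zigzag of weak equivalences between $(NSX_{/y})_x$ and $(X_{/y})_x$ that is natural in $(X,x,y)$. Composing with $\eta$ gives a natural endomorphism of the mapping space functor on the $\infty$-category of bipointed $\infty$-categories. This functor is corepresented by $\Delta[1]$, and its value there is contractible. By the Yoneda lemma the endomorphism is an equivalence. So $\eta$ is fully faithful, and hence an equivalence.

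It follows from Proposition \ref{nerve} that $S$ preserves weak equivalences and $\pi$. Lemma \ref{structure} then gives $NS\approx\id$.
\end{proof}

\section{Recovering an $E$-category from its nerve}\label{span}

Lemma \ref{structure} does not apply to the composite $SN$, so we must construct a compatible zigzag directly. The idea is to represent an object $y$ by a right fibration over $NA$ on which the morphisms of $A$ act strictly. The obvious choice $NA_{/y}$ has no such action, because reparametrizations on the left and on the right do not commute. We fix this problem by letting them act on different halves of the interval.

Every path is uniquely of the form $\mu(m',m'')$. For $q\in E(k+1)$, define $q^L$ and $q^R$ in $E(k+1)$ by their effect on paths:
\begin{equation}\label{halves}
\begin{aligned}
q^L(c_1,\dots,c_k,\mu(m',m''))&=\mu(q(c_1,\dots,c_k,m'),m''),\\
q^R(\mu(m',m''),c_1,\dots,c_k)&=\mu(m',q(m'',c_1,\dots,c_k)).
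\end{aligned}
\end{equation}
An element of $E(l)$ is determined by its effect on the consecutive unit segments of $[0,l]$. So an identity between operations that holds for paths holds in every $E$-category. In particular, \eqref{halves} holds in any $E$-category $A$. Likewise, the operations $q^L$ and $q^R$ define associative and unital left and right actions of $A$ on its mapping spaces, and these two actions commute.

For an object $y$, let $A^y$ be obtained from $A$ by adding an object $\infty$, with
\[ A^y(x,\infty)=A(x,y),\qquad A^y(\infty,\infty)=\ast,\qquad A^y(\infty,x)=\varnothing. \]
For $m\in A^y(x,\infty)$, define the composite $p(c_1,\dots,c_k,m,1_\infty,\dots,1_\infty)$ to be $q^L(c_1,\dots,c_k,m)$, where $q=\min(p,k+1)$. Let
\[ R^y=N(A^y)_{/\infty}\times_{N(A^y)}NA, \]
which is a right fibration over $NA$. An $r$-simplex of $R^y$ is a functor $Q^{r+1}\to A^y$ that takes $r+1$, and no other object, to $\infty$. Let $\kappa$ be the composite
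\[ \Sing A(x,y)\xrightarrow{\ \mu(1_x,-)\ }\Sing A^y(x,\infty)\xrightarrow{\ \rho\ }R^y_x. \]
By \eqref{halves}, it is given by $(\kappa a)(\omega)=\mu(1_x,a(e\omega))$.

\begin{lemma}\label{represent}
The map $\kappa$ is a weak equivalence, and $\kappa(1_y)$ is terminal in $R^y$.
\end{lemma}

\begin{proof}
The operations $\mu(1,-)$ and $\mu(-,1)$ are homotopic to the identity, so the first claim follows from Proposition \ref{nerve}. By \eqref{halves}, applying $\mu(-,1_y)$ to the values on $Q^{r+1}(i,r+1)$ defines a map $NA_{/y}\to R^y$ over $NA$. On fibers it corresponds under $\rho$ to $\mu(-,1_y)$, so it is an equivalence. It takes the identity of $y$ to $\kappa(1_y)$.
\end{proof}

We now let $A$ act on these fibrations. Take an $r$-simplex $F$ of $R^{y_0}$, and maps $q\colon\Delta^r\to E(l+1)$ and $b_j\colon\Delta^r\to A(y_{j-1},y_j)$. Let $q\langle F,b_1,\dots,b_l\rangle$ agree with $F$ on $Q^r$, and let it take $\omega\in Q^{r+1}(i,r+1)$ to
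\[ q(e\omega)^R\bigl(F\omega,b_1(e\omega),\dots,b_l(e\omega)\bigr). \]
This is an $r$-simplex of $R^{y_l}$, by \eqref{endpoint} and because the two actions commute. We obtain an associative and unital action by simplicial maps over $NA$. By \eqref{halves}, it satisfies
\begin{equation}\label{kappa}
q\langle\kappa a,b_1,\dots,b_l\rangle=\kappa\bigl(q(a,b_1,\dots,b_l)\bigr).
\end{equation}

\begin{definition}
Let $GA$ have the same objects as $A$. A $K$-point of $GA(x,y)$ is a pair $(a,w)$, where $a\colon K\to A(x,y)$ and $w$ is a directed germ over $K$ in $R^y$, with start $\kappa\circ\Sing a$ and constant end $\kappa(1_y)$.

The composite of $(a_1,w_1),\dots,(a_k,w_k)$ under $p$ is $(p(a_1,\dots,a_k),w)$, where on a sufficiently small simplex $\sigma$ in $U_i$ we set
\begin{equation}\label{compose}
w(\sigma)=p^{(i)}\langle w_i(\hat p_i\sigma),a_{i+1},\dots,a_k\rangle,\qquad p^{(i)}=\max(p-i+1,0).
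\end{equation}
Here $p^{(i)}$ and the $a_j$ are pulled back along the projection of $\sigma$ to $K$. The nullary composite is $1_x$ with the constant germ.
\end{definition}

Note that $p^{(i)}$ is the operation $p$ with units inserted in its first $i-1$ places. By \eqref{kappa}, the formulas for $U_i$ and $U_{i+1}$ both give
\[ \kappa\bigl(p(1,\dots,1,a_{i+1},\dots,a_k)\bigr) \]
on $p^{-1}(i)$. So they glue, and the cases $i=0$ and $i=k$ show that $w$ has the correct start and end.

For associativity, compare a nested composite with the composite under $p(q_1,\dots,q_k)$. On the region belonging to the $j$th input of $q_i$, each applies the right action to the germ of that input, with units in all earlier places and the elements $a$ in all later places. They agree because the action is associative and $q_h(1,\dots,1)=1$ for all $h$. On the region belonging to a nullary $q_i$, they agree by \eqref{kappa}. The unit of $E$ acts trivially. Thus $GA$ is an $E$-category.

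\begin{theorem}\label{onestep}
The morphisms $N\colon\PL^+\to\QCat$ and $S$ are inverse strong equivalences.
\end{theorem}

\begin{proof}
By Proposition \ref{unit}, it remains to show that $SN\approx\id$. The functor $G$ preserves finite products, since $N$, $D$, and the construction of $R^y$ do. Forgetting $w$, and projecting $w$ to $NA$, give natural strict functors
\[ A\longleftarrow GA\longrightarrow SNA \]
that are the identity on objects. In the notation of Proposition \ref{lifting}, applied to $R^y\to NA$, we have
\[ GA(x,y)=A(x,y)\times_{L(R^y_x)}T. \]
So the left-hand functor is an acyclic fibration on mapping spaces. The map $A(x,y)\to L(R^y_x)$ is a weak equivalence, by Lemma \ref{represent} and Proposition \ref{plkan}. Hence so is $GA(x,y)\to T$, and the right-hand functor is a weak equivalence as well.

We still need a structure map $PY\to GPY$ with which both functors are compatible. Let $\gamma\colon K\times I\to Y$ be a family of paths from $x$ to $y$. For a point $(z,t)$ of $K\times I$, write
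\[ \gamma^{(z,t)}(s)=\gamma(z,\max(s,t)) \]
for the part of the path that remains at time $t$. For $\sigma\colon\Delta^r\to K\times I$, define $w_\gamma(\sigma)\colon Q^{r+1}\to(PY)^y$ by
\[ c\mapsto\gamma\sigma c\ \text{ on }Q^r,\qquad\omega\mapsto\mu\bigl(\gamma\sigma\bar\omega,\gamma^{\sigma(e\omega)}\bigr)\ \text{ on }Q^{r+1}(i,r+1). \]
This is a functor, by \eqref{endpoint} and \eqref{halves}, and it is natural in $[r]$. So $w_\gamma$ is a map $\Sing(K\times I)\to R^y$. Its start is $\kappa\circ\Sing\gamma$ and its end is constant at $\kappa(1_y)$.

Let us check that $\gamma\mapsto(\gamma,w_\gamma)$ is a strict functor. It preserves units. Suppose that $\gamma=p(\gamma_1,\dots,\gamma_k)$ and that $\sigma$ lies in $U_i$. Then $\gamma\sigma=\gamma_i\hat p_i\sigma$, so $w_\gamma(\sigma)$ agrees with \eqref{compose} on $Q^r$ and on the first half of the value at each $\omega$. Put $(z,t)=\sigma(e\omega)$. The two second halves are obtained by placing the $\gamma_j(z,-)$ end to end and precomposing with
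\[ s\mapsto p(z,\max(s,t))\qquad\text{and}\qquad s\mapsto\max(p(z,s),p(z,t)), \]
respectively. These maps are equal because $p$ is monotone.

Finally, $(\gamma,w_\gamma)$ projects to $\gamma$ in $PY$. It projects to $\sigma\mapsto(c\mapsto\gamma\sigma c)$ in $SNPY$, which is the image of $\gamma$ under the structure map of $SN$.
\end{proof}

\section{The homotopy hypothesis for $\omega$-groupoids}

Theorem \ref{onestep} lets us treat finitely many dimensions, with spaces of cells left over at the top. To remove those spaces, we need the following result.

\begin{theorem}\label{hh}
The functor $\Pi_\omega\colon\PL\to\Gpd$ is a strong equivalence.
\end{theorem}

We begin with an undirected form of the previous section. Let $A$ be an object of $\PL^+$ for which $hA$ is a groupoid, and put $\B A=LNA$. The points of $\B A$ are the objects of $A$. Define $G^0A$ in the same way as $GA$, but using no pasts, so that $w$ is a path in $LR^y$. The same formulas give a span
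\begin{equation}\label{gspan}
A\longleftarrow G^0A\longrightarrow P\B A
\end{equation}
that is compatible with structure maps. Here $R^y\to NA$ is a Kan fibration with contractible total space, so $LR^y\to\B A$ is a fibration with contractible total space by Proposition \ref{plkan}. The undirected form of Proposition \ref{lifting} is therefore just homotopy lifting and extension. As before, on mapping spaces the left-hand map in \eqref{gspan} is an acyclic fibration and the right-hand map is a weak equivalence.

Call a map of $\omega$-groupoids an \emph{$m$-equivalence} if it is bijective on $\pi$ of all iterated mapping objects of depth at most $m$. We use the same term for PL spaces, with iterated path spaces. By \eqref{gspan}, if $A\to A'$ is the identity on objects and an $m$-equivalence on mapping spaces, then $\B A\to\B A'$ is an $(m+1)$-equivalence.

\begin{lemma}\label{realization}
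There are a morphism of settings $X\colon\Gpd\to\PL$ and a compatible natural weak equivalence $\xi\colon\B X^+\to X$.
\end{lemma}

\begin{proof}
Let $X_0A$ be the discrete space $\pi A$, with structure map $Y\to\pi_0Y$. Let $X_{m+1}=\B X_m^+$, using the inclusion $\Gpd\subseteq\Gpd^+$. Passing to components gives a compatible map $X_1\to X_0$, which induces compatible maps $X_{m+1}\to X_m$. The last of these is an $m$-equivalence, by the observation above.

These maps are also fibrations. To see this by induction, suppose that $A\to A'$ is the identity on objects, is a fibration and a $0$-equivalence on mapping spaces, and that $hA$ is a groupoid. Then $NA\to NA'$ is an inner fibration by Lemma \ref{cubes}, and every edge lifts with given endpoints. Since its source and target are Kan complexes, it is a Kan fibration. Now apply Proposition \ref{plkan}.

Let $X=\lim X_m$. The homotopy groups in this tower of fibrations stabilize, so $X\to X_m$ is an $m$-equivalence. Hence $X$ is a morphism of settings. The maps $\B X^+\to\B X_m^+=X_{m+1}$ are $(m+1)$-equivalences, and they assemble to give $\xi$.
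\end{proof}

\begin{proof}[Proof of Theorem \ref{hh}]
Write $\Pi$ for $\Pi_\omega$. Let $\Pi_*\colon\PL^+\to\Tr_\omega^+\cong\Tr_\omega$ apply $\Pi$ to mapping spaces, so that $\Pi_*P=\Pi$. We construct a product-preserving functor $H\colon\Gpd\to\Tr_\omega$ with a structure map, and compatible natural maps
\[ A\xleftarrow{\ \epsilon\ }HA\xrightarrow{\ \nu\ }\Pi XA. \]
They are defined by the equation
\[ HA=H^+A\times_{\Pi_*X^+A}\Pi_*G^0X^+A, \]
where the pullback is taken along $\nu^+$ and the left-hand map of \eqref{gspan}. The map $\epsilon$ is the first projection followed by $\epsilon^+$. The map $\nu$ is the second projection followed by
\[ \Pi_*G^0X^+A\longrightarrow\Pi\B X^+A\xrightarrow{\ \Pi\xi\ }\Pi XA. \]
The structure map is induced by those of the three terms of the pullback.

This definition is a recursion on dimension. On objects we take $HA$ to agree with $A$, with $\epsilon$ the identity and $\nu$ given by $\xi$. The cells and operations of the right-hand side through dimension $k+1$ involve $H$, $\epsilon$, $\nu$, and the structure map only through dimension $k$. Preservation of products and compatibility pass through each step.

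On mapping objects we obtain a pullback square
\[ \xymatrix{HA(x,y)\ar[r]\ar[d]&\Pi\bigl(G^0X^+A(x,y)\bigr)\ar[d]\\ H(A(x,y))\ar[r]^-{\nu}&\Pi X(A(x,y)).} \]
Call a map of $\omega$-categories \emph{full} if it is surjective on objects, and on the objects of all iterated mapping objects. Full maps are stable under pullback, and $\Pi$ takes acyclic fibrations to full maps. So both vertical maps are full. On $HA(x,y)$, the map $\epsilon$ is the left-hand vertical map followed by $\epsilon$ for $A(x,y)$. By induction on dimension, $\epsilon$ is full. Lifting inverses and their witnesses, we see that $HA$ is an $\omega$-groupoid and that $\epsilon$ is a weak equivalence.

The map $\nu$ is a $0$-equivalence, since $\pi HA\cong\pi A\cong\pi_0\B X^+A\cong\pi_0XA$. Suppose that it is an $m$-equivalence for all $A$. Then so is the top map of the square. On $HA(x,y)$, the map $\nu$ is this top map followed by a weak equivalence. Hence $\nu$ is an $(m+1)$-equivalence, and by induction it is a weak equivalence. We conclude that $\Pi X\approx\id$.

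Finally, the structure map $\Pi Y\to H\Pi Y$ is a section of $\epsilon$, so it is a weak equivalence. Its composite with $\nu$ is $\Pi$ applied to the structure map $Y\to X\Pi Y$. Since $\Pi$ reflects weak equivalences, we get $\id\approx X\Pi$.
\end{proof}

\section{Comparison of models}

We now apply Theorem \ref{onestep} levelwise.

\begin{prop}\label{step}
For each $n\geq0$ there is a strong equivalence $\css_n^+\to\css_{n+1}$ that preserves homotopy categories and mapping objects up to equivalence.
\end{prop}

\begin{proof}
For $n=0$, we use the composite
\[ \css_0^+\xrightarrow{\ L^+\ }\PL^+\xrightarrow{\ N\ }\QCat\longrightarrow\css_1. \]
It is a strong equivalence by Lemma \ref{formal}, Theorem \ref{onestep}, and Propositions \ref{plkan} and \ref{qcatcss}. By Proposition \ref{nerve}, it preserves homotopy categories, and it preserves mapping spaces naturally in $(A,x,y)$.

In general, let $\I=(\Delta^{\op})^n$, with initial object $\mathbf 0$. Call an $\I$-diagram $A$ in a setting \emph{covered} if every map $\pi A_{\mathbf 0}\to\pi A_i$ is surjective. By Lemma \ref{formal}, covered diagrams in $\css_0^+$ are strongly equivalent to covered diagrams in $\css_1$.

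An object of $(\css_0^\I)^+$ is the same as a diagram in $\css_0^+$ with constant set of objects, and such a diagram is covered. This inclusion has a retraction. It takes a covered diagram $A$ to the $E$-category with the objects of $A_{\mathbf 0}$ and with mapping objects $i\mapsto A_i(x_i,y_i)$, where $x_i$ is the image of $x$. The resulting map to $A$ is a compatible natural weak equivalence, because $A$ is covered.

Thus $(\css_0^\I)^+$ is strongly equivalent to the setting of covered diagrams in $\css_1$. The subcategory $\css_n^+$ is the preimage of the class $\W_0$ of covered diagrams $W$ whose mapping diagrams $i\mapsto\Map_{W_{\bullet,i}}(x_i,y_i)$ are $n$-fold complete Segal spaces. By Lemma \ref{formal}, it remains to show that $\W_0=\css_{n+1}$.

If $W$ is an $(n+1)$-fold complete Segal space, then every Segal space $W_{\bullet,i}$ is complete \cite[Lemma 2.8]{jfs}. It follows that $W$ lies in $\W_0$. Conversely, for $W$ in $\W_0$, form the homotopy pullbacks
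\[ W'_{k,i}=W_{k,i}\times^h_{(W_{0,i})^{k+1}}(W_{0,\mathbf 0})^{k+1}. \]
The diagram $W'_k$ lies over a constant space, and its fibers are products of mapping diagrams. So it is an $n$-fold complete Segal space, and $W'$ is an $(n+1)$-fold complete Segal space. Each $W'_{\bullet,i}\to W_{\bullet,i}$ is then a fully faithful and essentially surjective map of complete Segal spaces. Such a map is a levelwise equivalence \cite[7.6]{rezk}, so $W$ lies in $\css_{n+1}$.
\end{proof}

\begin{theorem}\label{main}
For each $n\geq0$, the settings $\Tr_{\infty,n}$, $\PL^{+n}$, and $\css_n$ are strongly equivalent. These equivalences preserve homotopy categories and, inductively, mapping objects. In particular, the localization of $\Tr_{\infty,n}$ at its weak equivalences is $\Cat_{(\infty,n)}$.
\end{theorem}

\begin{proof}
The case $n=0$ is Theorem \ref{hh} together with Proposition \ref{plkan}. The inductive step is Lemma \ref{formal}(2) followed by Proposition \ref{step}.
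\end{proof}

\section{Rigidification of algebraic structures}

By a \emph{theory} we mean a category $\T$ enriched in $\PL$ whose objects are the finite lists in a set of sorts, each list being the enriched product of its entries. Any discrete or topological algebraic theory is an example. A \emph{homotopy coherent $\T$-algebra} in an $\infty$-category is a functor that preserves finite products, defined on the coherent nerve of $\Sing\T$.

\begin{definition}
A \emph{strict $\T$-algebra} in a setting $\V$ consists of objects $A_t$ and associative, unital actions
\[ \Pi\T(t,t')\times A_t\to A_{t'}, \]
such that the projections exhibit each $A_t$ as the product of the objects assigned to the entries of $t$. We denote by $\Alg_\T(\V)$ the category of these algebras and the maps that commute with the actions. Its weak equivalences are the objectwise ones.
\end{definition}

Similarly, if $\mathcal O$ is a topological operad, we write $\Alg_{\mathcal O}(\V)$ for the category of algebras over $\Pi\mathcal O$.

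\begin{theorem}\label{rigid}
Let $\T$ be a theory and let $n\geq0$. The localizations of $\Alg_\T(\Tr_{\infty,n})$ and $\Alg_\T(\Tr_n)$ are the $\infty$-categories of homotopy coherent $\T$-algebras in $\Cat_{(\infty,n)}$ and $\Cat_{(n,n)}$, respectively. The same holds for algebras over a topological operad on which the symmetric groups act freely.
\end{theorem}

\begin{proof}
A morphism of settings induces a functor on strict algebras, by restriction along its structure map. A compatible natural weak equivalence induces a natural weak equivalence of such functors. By Theorem \ref{main}, for the first claim it therefore suffices to treat $\Alg_\T(\css_n)$.

Let $\mathcal A$ be the category of strict $\Sing\T$-algebras in simplicial sets. It has a combinatorial simplicial model structure with objectwise weak equivalences and fibrations \cite[7.1]{rezkproper}. We recall why it presents homotopy coherent algebras in spaces. The representable algebras are cofibrant and fibrant, and their mapping spaces are those of $\Sing\T^{\op}$. They corepresent the evaluation functors. These functors jointly detect weak equivalences, and they preserve filtered colimits and geometric realizations. So the claim follows from \cite[5.5.8.22]{htt}.

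By \cite[4.2.4.4]{htt}, diagrams $(\Delta^{\op})^n\to\mathcal A$ then present homotopy coherent algebras in $n$-fold simplicial spaces. The category $\Alg_\T(\css_n)$ consists of the projectively fibrant diagrams whose value at each sort is an $n$-fold complete Segal space. This condition is invariant under weak equivalence, so the localization is the corresponding full subcategory, as required.

For $\Tr_n$, consider the morphism $\pi_0\colon\PL\to\Sets$ and the inclusion $\iota$ of discrete spaces. We have $\pi_0\iota\cong\id$, and a compatible natural map $\id\to\iota\pi_0$. Apply $(-)^{+n}$ and pass to algebras. The resulting natural map is a weak equivalence on those algebras in $\PL^{+n}$ whose $n$-fold iterated mapping spaces are homotopy discrete. So $\Alg_\T(\Tr_n)$ has the same localization as this full subcategory. By Theorem \ref{main}, it corresponds to the algebras in $\Cat_{(n,n)}$.

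For an operad with free symmetric group actions, strict algebras in simplicial sets again present homotopy coherent algebras in spaces \cite[7.11]{ps}, and the rest of the proof is unchanged.
\end{proof}

For example, the theory with no operations shows that $\Tr_n$ models $\Cat_{(n,n)}$. The theory of monoids shows that strict monoids model monoidal $(\infty,n)$-categories. The Barratt--Eccles operad gives a model for symmetric monoidal $(\infty,n)$-categories in which the tensor product is a strict functor that is strictly associative and unital.

Call an object $A$ of $\Tr_n$ an \emph{$n$-groupoid} if $n=0$, or if $hA$ is a groupoid and all mapping objects are $(n-1)$-groupoids. For $n\leq\omega$, a \emph{Picard $n$-groupoid} is a strict algebra over the Barratt--Eccles operad whose underlying object $A$ is an $n$-groupoid, and for which the monoid $\pi A$ is a group.

\begin{cor}\label{stable}
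Let $0\leq n\leq\omega$.
\begin{enumerate}
\item The functor $\Pi_n$ induces an equivalence from the $\infty$-category of homotopy $n$-types to the localization of the category of $n$-groupoids.
\item The localization of the category of Picard $n$-groupoids is the $\infty$-category of connective spectra with no homotopy above degree $n$.
\end{enumerate}
\end{cor}

\begin{proof}
For $n=\omega$, part (1) is Theorem \ref{hh}. For finite $n$, the $n$-groupoids correspond to the $\infty$-groupoids in $\Cat_{(n,n)}$, which are the $n$-types. If $Y$ is an $n$-type, then $\Pi Y\to\iota^{+n}\Pi_nY$ is a weak equivalence in $\PL^{+n}$. By Lemma \ref{formal}(1), its source corresponds to $Y$.

By Theorem \ref{rigid} and part (1), Picard $n$-groupoids model grouplike $E_\infty$-spaces that are $n$-types. So (2) follows from the recognition principle for infinite loop spaces \cite[5.2.6.26]{ha}.
\end{proof}

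Discreteness also lets us read the periodic table literally. Call an object \emph{$k$-degenerate} if it has exactly one cell in each dimension below $k$.

\begin{cor}\label{periodic}
Let $k\geq1$. The full subcategories of $k$-degenerate objects in $\Tr_{\infty,n+k}$ and in $\Tr_{n+k}$ localize to the $\infty$-categories of $E_k$-algebras in $\Cat_{(\infty,n)}$ and in $\Cat_{(n,n)}$, respectively. For $k\geq n+2$, the latter is the $\infty$-category of symmetric monoidal $(n,n)$-categories.
\end{cor}

\begin{proof}
Since $E(0)$ is a point, an object $x$ of $A$ is the same as a strict map from the terminal object to $A$. Call $(A,x)$ \emph{connected} if $\pi$ takes the value of a point on each of the first $k$ terms of
\[ A,\quad A(x,x),\quad A(x,x)(1_x,1_x),\quad\dots. \]
By Theorem \ref{rigid} for the theory of pointed objects, the connected pairs model the pointed $(\infty,n+k)$-categories, or the pointed $(n+k,n+k)$-categories, that have the same property. These are equivalent to $E_k$-algebras by \cite[\S 6.3]{gh}.

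Let $A'\subseteq A$ have $x$ and its iterated units as its only cells in dimensions below $k$, and have all higher cells with these boundaries. Every operation takes iterated units on $x$ to iterated units on $x$, again because $E(0)$ is a point. So $A'$ is a $k$-degenerate subobject. When $(A,x)$ is connected, $A'\to A$ is a natural weak equivalence. Hence the $k$-degenerate objects and the connected pairs have the same localization. The last claim is the stabilization theorem \cite[\S 6.2]{gh}.
\end{proof}

\begin{remark}\label{original}
Our operad is a suboperad of Trimble's. So an $n$-category in his original sense restricts to an object of $\Tr_n$ with the same cells, and it has an underlying $(n,n)$-category. His fundamental $n$-groupoid of a space restricts to ours, so it determines the $n$-type of the space. We do not assert that restriction is an equivalence. Monotonicity was used to define $S$ and in the proof of Theorem \ref{onestep}. Piecewise linearity supplies the triangulations in Propositions \ref{plkan} and \ref{lifting}.
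\end{remark}

\section{Proof of Proposition \ref{lifting}}\label{deferred}

We treat the two maps separately. Throughout, $K=\Delta^m$. Given a finite set of pasts over $K$ and a triangulated subpolyhedron $Z\subseteq K\times I$, let $J(Z)$ consist of the singular simplices that lie in a closed simplex of $Z$ and satisfy the condition imposed by each past. The construction $J$ preserves unions and intersections of subcomplexes.

\begin{lemma}\label{anodyne}
Suppose that $K\times I$ and $K$ are triangulated so that the projection is simplicial, and so that $K\times1$ and the given pasts are subcomplexes. Then the inclusion
\[ J\bigl((\partial K\times I)\cup(K\times1)\bigr)\to J(K\times I) \]
is right anodyne.
\end{lemma}

\begin{proof}
Call a simplex $\tau$ of $K\times I$ \emph{vertical} if the projection is not injective on it. Such a simplex has exactly one vertical edge, with lower vertex $a$ and upper vertex $b$. Let $\tau^+$ be the facet opposite $a$, and let $\Lambda\tau$ be the union of the facets that contain $b$.

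Over each simplex of $K$, the vertical simplices form a stack, each resting on the upper facet $\tau^+$ of the one below. Go through the simplices of $K$ that are not in $\partial K$ in order of increasing dimension, and through each stack from the top down. In this way $K\times I$ is built from $(\partial K\times I)\cup(K\times1)$ by attaching vertical simplices $\tau$ along $\Lambda\tau$. So it suffices to show that $J(\Lambda\tau)\to J(\tau)$ is right anodyne.

Preorder the points of $K\times I$ by setting $u\leq v$ if each of the given pasts that contains $v$ also contains $u$. Since $\tau$ is convex, $J(\tau)$ maps by an acyclic fibration to the nerve of the induced preorder on $\tau$, and likewise for $\tau^+$. Let $v$ be an interior point of $\tau^+$. A past that contains $v$ contains the interior points of $\tau$ just below $v$. As it is a subcomplex, it contains all of $\tau$. Therefore $v$ is terminal in both of the quasi-categories $J(\tau^+)$ and $J(\tau)$. By cancellation, $J(\tau^+)\to J(\tau)$ is right anodyne.

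The complex $\Lambda\tau$ is built from $\tau^+$ by attaching the proper vertical faces $\tau'$ of $\tau$ along $\Lambda\tau'$, in order of increasing dimension. By induction on the dimension of $\tau$, the map $J(\tau^+)\to J(\Lambda\tau)$ is right anodyne. A second cancellation completes the proof.
\end{proof}

\begin{proof}[Proof that $T\to SX(x,y)$ is an acyclic fibration]
Take a $K$-point $\phi$ of $SX(x,y)$ and a lift $w$ to $T$ over $\partial K$. Only finitely many covers and pasts are needed to represent these germs and the equalities between them. Extend the pasts to $K$, and choose a triangulation as in Lemma \ref{anodyne} in which the members of all the covers are subcomplexes.

Then $\phi$ is defined on $J(K\times I)$. The germ $w$ and the constant map at $\top$ give a lift of it on $J((\partial K\times I)\cup(K\times1))$. By Lemma \ref{anodyne}, this lift extends to $J(K\times I)$. Its start lies over the constant germ $x$, and hence in $L(R_x)$.
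\end{proof}

\begin{proof}[Proof that $T\to L(R_x)$ is an acyclic fibration]
Take $w\colon\partial K\to T$ and an extension $b\colon K\to L(R_x)$ of its start. Let $Z$ be the boundary of $K\times I$. Extend the pasts of $w$ to $K$ by adding $K\times0$. Add one further past
\[ C=(K\times0)\cup(\partial K\times[0,1-\varepsilon]), \]
with $\varepsilon>0$ so small that $C$ contains all the others. For a fine enough triangulation of $Z$, the germs $w$ and $b$ and the constant map at $\top$ glue to a map $\psi\colon J(Z)\to R$.

The map $\psi$ takes every point of $Z\setminus C$ to a terminal object. Indeed, such a point is joined to $K\times1$ by finitely many vertical segments, each of which lies in a simplex of $Z$ and misses all the pasts. The singular complex of such a segment is a Kan complex inside $J(Z)$, so its edges go to equivalences.

Choose a collar $V$ of $Z$ in $K\times I$, with retraction $r\colon V\to Z$. Cover $K\times I$ by the closure of the complement of $V$ and the sets $r^{-1}(\tau)$, for $\tau$ a simplex of $Z$. Together with our pasts, this cover is an index $\lambda$. If all the vertices of a simplex $\sigma$ of $J_\lambda$ lie in $Z$, then $r\sigma$ lies in $J(Z)$. We extend $\psi$ to these simplices by $\sigma\mapsto\psi(r\sigma)$, and we send all the points outside $Z$ to $\top$.

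Every remaining simplex has a vertex outside $C$. Its last vertex is then also outside $C$, and so goes to a terminal object. We can therefore extend over the remaining simplices by induction on dimension. The result is a $K$-point of $T$ that starts at $b$ and restricts to $w$.
\end{proof}

\end{document}
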